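\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\numberwithin{equation}{section}

\title{A necessary and sufficient condition for intermittency\\ in the stochastic heat equation with L\'evy noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

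\begin{document}
\maketitle

\begin{abstract}\noindent
We determine when the stochastic heat equation on $\R^d$ with a centered pure-jump L\'evy space--time white noise is intermittent. Let $\al=1+2/d$. For jumps of either sign and a mildly regular Lipschitz nonlinearity $\si$, there are exactly two cases. If $d\ge3$, the L\'evy measure has a finite moment of order $\al$, and $\int^\infty|\si(u)|^\al u^{-1-\al}\,\dd u<\infty$, then the moments of order below $\al$ stay bounded and nontrivial invariant measures exist. Otherwise all moments of order above one are unbounded, and there is no nontrivial homogeneous invariant measure with finite mean. The noise intensity plays no role. For positive jumps and monotone $\si$, we show that in the second case all mass concentrates in peaks of diverging height. In the first case the solution converges to a stationary field that depends only on the initial density and has an exact Pareto tail. The same integral, taken at zero, decides whether a finite initial mass survives.
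\end{abstract}

\noindent\emph{AMS 2020 Subject Classifications:} primary 60H15, 37H15; secondary 60G51, 37L40, 35B40.

\smallskip
\noindent\emph{Keywords:} integral test; intermittency; invariant measure; L\'evy noise; local extinction; stochastic heat equation.

\section{Introduction}

This paper concerns the long-time behavior of
\begin{equation}\label{SHE}
\partial_tY(t,x)=\tfrac12\Delta Y(t,x)+\si(Y(t,x))\dot\Lambda(t,x),\qquad Y(0,\cdot)=f,
\end{equation}
on $(0,\infty)\times\R^d$. Here $\si$ is Lipschitz with constant $L$, and
\[
\Lambda(\dd t,\dd x)=\int_\R z\,(\mu-\nu)(\dd t,\dd x,\dd z),
\]
where $\mu$ is a Poisson measure on $\R\times\R^d\times\R$ with intensity $\nu=\dd t\,\dd x\,\la(\dd z)$ and $\la\neq0$ is a L\'evy measure. A time change absorbs any diffusion constant into $\la$. We write
\[
\al=1+\frac2d,\qquad m_\la(q)=\int_\R|z|^q\,\la(\dd z),
\]
and make the usual assumption \cite{SLB,CK19} that $m_\la(p)<\infty$ for some $p\in[1,\al)$. We may and do take $p\le2$. Let $g(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$ and let $P_t$ be the heat semigroup. The mild solution $Y=Y^f$ satisfies
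\begin{equation}\label{mild}
Y=P_\cdot f+g\circledast\si(Y),\qquad (g\circledast\Phi)(t,x)=\int_0^t\int_{\R^d}g(t-s,x-y)\Phi(s,y)\,\Lambda(\dd s,\dd y).
\end{equation}

For a constant initial condition $\theta$, the field $Y^\theta(t,\cdot)$ is spatially ergodic with mean $\theta$. Intermittency is the tendency of its mass to gather in high and sparse peaks. We use a definition that does not prescribe the speed at which this happens.

\begin{definition}\label{def}
Let $\si(\theta)\ne0$.
\begin{enumerate}
\item $Y^\theta$ is \emph{intermittent} if the family $(Y^\theta(t,0))_{t\ge0}$ is not uniformly integrable.
\item $Y^\theta$ is \emph{completely intermittent} if it is nonnegative and, for every $K$, $\E[Y^\theta(t,0);Y^\theta(t,0)\le K]\to0$ as $t\to\infty$.
\end{enumerate}
\end{definition}

Property (1) forces all moments of order $q>1$ to be unbounded in time. By the ergodic theorem, property (2) says that the set $\{x:Y^\theta(t,x)>K\}$ has vanishing density and carries almost all of the mass.

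Put $\si^*(r)=\max_{|u|\le r}|\si(u)|$. The condition that governs the problem is
\begin{equation}\label{S}\tag{S}
d\ge3,\qquad m_\la(\al)<\infty\qquad\text{and}\qquad\int_1^\infty\frac{\si^*(u)^\al}{u^{1+\al}}\,\dd u<\infty .
\end{equation}

\subsection*{Review of literature}

Chong and Kevei \cite{CK19} assumed $|\si(u)|\ge c|u|$ and proved exponential growth of the moments of order $q$, for all $q\in(1,3)$ if $d=1$ and for $q$ near $\al$ if $d\ge2$. Shiozawa and Wang \cite{SW} study such questions for fractional Laplacians. For linear $\si$ and positive jumps, Berger, Chong and Lacoin \cite{BCL} showed that the mass concentrates exponentially fast in every dimension and at every noise intensity. At the other extreme, for constant $\si$, the integrability criterion of \cite{RR} gives a stationary solution exactly when $d\ge3$ and $m_\la(\al)<\infty$. Long-time moment bounds for nonlinear L\'evy-driven equations, under integrability and size conditions on the kernel, appear in \cite{Chong}. Tails at a fixed time are studied in \cite{CK22} for additive noise and in \cite{CK23} for linear $\si$. To our knowledge, the boundary between stationarity and intermittency for \eqref{SHE} has not been located.

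For spatially regular Gaussian noise, and for interacting diffusions on a lattice, invariant measures in $d\ge3$ are constructed under a bound on the size of the noise or of the Lipschitz constant \cite{Shiga,CG,GL,CE,HChen}. For linear $\si$ there is a phase transition in the noise intensity, at a point that is not explicit \cite{GdH}. Sublinear coefficients are treated in \cite{CX}, and the decay of the total mass in \cite{CCKK}.

\subsection*{Summary of results}

Our main result, Theorem~\ref{main}, states that \emph{the solution is intermittent if and only if \eqref{S} fails}, and that \eqref{S} is equivalent to the existence of a nontrivial invariant measure. It allows jumps of both signs, needs no monotonicity of $\si$, and involves no smallness condition. In contrast to the Gaussian case, the criterion is explicit and does not depend on the noise intensity. It also shows that linear growth of $\si$ is not the threshold for intermittency. For $d\ge3$, bounded jumps and $\si(u)\sim u/(\log u)^r$, the threshold is $r=d/(d+2)$.

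Where the comparison principle is available, we identify the limit as $t\to\infty$ in both phases. If \eqref{S} fails, the solution is completely intermittent (Theorem~\ref{complete}). If \eqref{S} holds, it converges to a stationary field determined by the noise and the initial density, and we classify the invariant measures (Theorem~\ref{ergodic}). A second integral test decides the survival of a finite mass (Theorem~\ref{finite}). Finally, for $d\ge3$, the phase can be read off from the tail of the solution at any fixed time (Theorem~\ref{tails}).

The criterion comes from the scaling identity
\begin{equation}\label{level}
\big|\{(t,x):g(t,x)>r\}\big|=c_d\,r^{-\al},\qquad c_d=\frac{d^{d/2}}{\pi(d+2)^{1+d/2}},
\end{equation}
which holds for large and small $r$ alike. An atom of size one raises the solution above $u$ on a set of volume about $u^{-\al}$. A second atom in that set creates a mass $\si(u)$, which is later felt on a set of volume about $\si(u)^\al$. So a given point feels about $(\si(u)/u)^\al$ such pairs for each dyadic value of $u$, and the integral in \eqref{S} adds these up. Clusters of nearby atoms were first used, for linear $\si$, in the change of measure of \cite{BCL}. Our argument replaces the change of measure by a bound on a quadratic variation, which needs neither linearity nor positivity. The $L^1$ coupling used for positive jumps follows the method of \cite{LS,Shiga,CG}.

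We do not treat noise with a drift or a Gaussian part, and we obtain no growth rates in the intermittent phase. Uniqueness of the invariant measures remains open outside the monotone setting.

Below, $c$ and $C$ are positive constants that may change from line to line, $\|\cdot\|_q$ is the norm of $L^q(\Omega)$, and $\F_t$ is generated by $f$ and the noise up to time $t$. Random initial conditions are independent of the noise. A random field is \emph{homogeneous} if its law is invariant under spatial translations.

\section{Absence of intermittency}\label{sec2}

The heat kernel lies in no space $L^q((0,\infty)\times\R^d)$, so the moment inequalities of \cite{CK19} need an exponential weight in time. By \eqref{level}, it does lie in weak $L^\al$, and this gives an estimate without a weight.

\begin{proposition}[Weak-type stochastic Young inequality]\label{young}
Let $d\ge3$. Let $\Phi$ be predictable, and let $\xi\ge0$ be a random variable that stochastically dominates $|\Phi(s,y)|$ for every $(s,y)$. Then, for all $t$, $x$ and $r>0$,
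\[
\P\big[|(g\circledast\Phi)(t,x)|>r\big]\le C\,m_\la(\al)\,\E[\xi^\al]\,r^{-\al},
\]
where $C$ depends only on $d$.
\end{proposition}

The integral in \eqref{S} measures what is lost in passing from this weak-type bound back to a moment of order $\al$ of $\si(Y)$.

\begin{theorem}[Uniform tail bound]\label{upper}
Assume \eqref{S}. For every $K_0$ there is $K$ such that, whenever $|f|\le K_0$,
\begin{equation}\label{tailbound}
\P[|Y(t,x)|>r]\le(K/r)^\al\qquad\text{for all }t,x,r.
\end{equation}
Moreover, uniformly in such $f$,
\begin{equation}\label{smooth}
\lim_{\tau\to\infty}\sup_{t,x}\E\big|P_\tau Y(t,\cdot)(x)-P_{t+\tau}f(x)\big|=0.
\end{equation}
\end{theorem}

\section{Intermittency}\label{sec3}

\subsection{General noise}

The converse of Theorem~\ref{upper} needs some regularity of $\si$.

\begin{assumption}\label{A}
The function $\si$ has at most one zero, and $|\si(u)|\ge c\,\si^*(|u|)$ for all large $|u|$.
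\end{assumption}

This includes all coefficients with $|\si(u)|\ge c|u|$. The key fact is that, when \eqref{S} fails, the noise cannot remain active on a solution that is bounded in $L^1$. We measure its activity by
\[
n_\eps(s)=\int_s^{s+1}\P[|\si(Y(r,0))|>\eps]\,\dd r.
\]

\begin{proposition}\label{key}
Suppose that Assumption~\ref{A} holds and \eqref{S} fails. There are numbers $w_j\ge0$ with $\sum_jw_j=\infty$ and the following property. If $f$ is homogeneous and $\sup_{t>0}\E|Y(t,0)|<\infty$, then for every $\eps>0$,
\[
\sup_{t>0}\sum_{1\le j\le t}w_j\one_{\{n_\eps(t-j)\ge\eps\}}<\infty.
\]
\end{proposition}

By Lemma~\ref{stab} below, \eqref{SHE} defines a Feller semigroup on $E=L^1(\R^d,e^{-|x|}\dd x)$. An invariant probability measure has \emph{finite mean} if $\int_{[0,1]^d}|f|$ is integrable under it. It is \emph{trivial} if it is the point mass at a constant that is a zero of $\si$.

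\begin{theorem}[Criterion for intermittency]\label{main}
Let Assumption~\ref{A} hold and let $\si(\theta)\ne0$. The following are equivalent.
\begin{enumerate}
\item Condition \eqref{S} holds.
\item $\sup_t\E[|Y^\theta(t,0)|^q]<\infty$ for all $q\in(0,\al)$.
\item $Y^\theta$ is not intermittent.
\item There is a nontrivial homogeneous invariant measure with finite mean.
\end{enumerate}
\end{theorem}

\begin{example}
Let $d\ge3$ and $m_\la(\al)<\infty$. Suppose that $\si$ has at most one zero and $|\si(u)|\sim|u|/(\log|u|)^r$ as $|u|\to\infty$. Then $Y^\theta$ is intermittent if and only if $r\le d/(d+2)$. For $r>0$ we have $|\si(u)|\le C_\eps+\eps|u|$ for every $\eps>0$, so \eqref{contract} below, with arbitrarily small $\beta$, shows that $\E[|Y^\theta(t,0)|^p]$ grows subexponentially. Intermittency can thus occur without a positive moment Lyapunov exponent.
\end{example}

\subsection{Noise with positive jumps}

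\begin{assumption}\label{B}
The measure $\la$ is carried by $(0,\infty)$. The function $\si$ is nondecreasing, with $\si(0)=0$ and $\si(u)>0$ for $u>0$. Initial conditions are nonnegative.
\end{assumption}

Solutions are then nonnegative. So we may take $\si$ to be odd, and Assumption~\ref{A} holds.

\begin{theorem}[Complete intermittency]\label{complete}
Suppose that Assumption~\ref{B} holds and \eqref{S} fails. For every bounded $f$,
\[
\lim_{t\to\infty}\sup_x\E[Y(t,x)\wedge1]=0.
\]
In particular, $Y^\theta$ is completely intermittent for every $\theta>0$. The moment $\E[Y^\theta(t,0)^q]$ tends to $0$ for $q\in(0,1)$ and to $\infty$ for $q>1$.
\end{theorem}

For localized initial data, the total mass $W_t=\int Y(t,x)\,\dd x$ is a nonnegative martingale. Whether its limit $W_\infty$ vanishes depends on the behavior of $\si$ at zero.

\begin{theorem}[Survival of a finite mass]\label{finite}
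Let Assumption~\ref{B} hold, with $d\ge3$ and $m_\la(\al)<\infty$. Suppose that $\si(u)/u\ge c\,\si(r)/r$ for $0<r\le u\le1$. Let $f$ be bounded and compactly supported, with $W_0>0$. Then
\[
\P[W_\infty>0]>0\qquad\Longleftrightarrow\qquad\int_0^1\frac{\si(u)^\al}{u^{1+\al}}\,\dd u<\infty.
\]
\end{theorem}

The regularity hypothesis holds if $\si$ is convex near $0$, or if $\si'(0)>0$. In the latter case the mass always dies out.

\section{Stationary solutions and tails}\label{sec4}

Let $Y^{\theta,s}$ be the solution started from the constant $\theta$ at time $s\in\R$.

\begin{theorem}[Convergence to equilibrium]\label{ergodic}
Let Assumption~\ref{B} and \eqref{S} hold.
\begin{enumerate}
\item For every $\theta\ge0$, the limit $\bar Y^\theta(t,x)=\lim_{s\to-\infty}Y^{\theta,s}(t,x)$ exists in $L^q$ for all $q\in[1,\al)$. It is stationary in space and time, has mean $\theta$, and satisfies
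\begin{equation}\label{eternal}
\bar Y^\theta(t,x)=\theta+\int_{-\infty}^t\int_{\R^d}g(t-s,x-y)\si(\bar Y^\theta(s,y))\,\Lambda(\dd s,\dd y).
\end{equation}
\item If $f$ is homogeneous and spatially ergodic with mean $\theta<\infty$, then $\E|Y^f(t,x)-\bar Y^\theta(t,x)|\to0$ as $t\to\infty$.
\item The homogeneous invariant measures on nonnegative functions with finite mean are exactly the mixtures, with finite mean, of the laws of $\bar Y^\theta(0,\cdot)$, $\theta\ge0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Tails]\label{tails}\leavevmode
\begin{enumerate}
\item Let $d\ge3$, let Assumption~\ref{A} hold, and fix $t>0$ and $\theta$ with $\si(\theta)\neq0$. As $r\to\infty$, the quantity $r^\al\,\P[|Y^\theta(t,0)|>r]$ tends to infinity if $Y^\theta$ is intermittent, and stays bounded otherwise.
\item In the setting of Theorem~\ref{ergodic}, for $\theta>0$,
\[
\lim_{r\to\infty}r^\al\,\P[\bar Y^\theta(0,0)>r]=c_d\,m_\la(\al)\,\E[\si(\bar Y^\theta(0,0))^\al]\in(0,\infty).
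\]
\end{enumerate}
\end{theorem}

\begin{remark}
Chong and Kevei suggested that intermittency of high order comes from the singularity of the heat kernel at small times, through peaks that trigger further peaks \cite[Remark~3.9]{CK19}. Part (1) shows that for $d\ge3$ this short-time mechanism decides whether there is any intermittency at all.
\end{remark}

\section{Proofs}

\subsection{Preliminaries}

For predictable $H$ and $q\in[1,2]$, the Burkholder--Davis--Gundy inequality gives
\begin{equation}\label{BDG}
\E\Big|\int H\,\dd(\mu-\nu)\Big|^q\le C\,\E\int|H|^q\,\dd\nu.
\end{equation}
Put $\chi=1-d(p-1)/2\in(0,1]$. The following lemma is an $L^p$ version of the estimates for rough initial data in \cite{CD}.

\begin{lemma}\label{stab}
Let $f$ be a signed measure with $\int e^{-|x|}|f|(\dd x)<\infty$. The Picard iterates for \eqref{mild} converge to a solution $Y^f$. It is the only solution with $\|Y(t,x)\|_p\le Ce^{Ct}(1+P_t|f|(x))$ for some $C$. For two such measures and $t\le T$,
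\begin{equation}\label{diff}
\big\|Y^f(t,x)-Y^{f'}(t,x)-P_t(f-f')(x)\big\|_p\le C_T\,t^{\chi/p}\,P_t|f-f'|(x).
\end{equation}
\end{lemma}

\begin{proof}
As a function of $y$, the product $g(t-s,x-y)g(s,y-w)$ is $g(t,x-w)$ times a Gaussian density of variance $s(t-s)/t$. Hence Minkowski's inequality gives, for a positive measure $m$,
\begin{equation}\label{kernel}
\int g(t-s,x-y)^p\,P_sm(y)^p\,\dd y\le C\big(s^{\chi-1}+(t-s)^{\chi-1}\big)P_tm(x)^p.
\end{equation}
Let $N(\Phi)=\sup_{t,x}e^{-\beta t}\|\Phi(t,x)\|_p/P_tm(x)$. By \eqref{BDG} and \eqref{kernel},
\begin{equation}\label{contract}
N(g\circledast\Phi)\le C\beta^{-\chi/p}N(\Phi).
\end{equation}
For large $\beta$ and $m=\dd x+|f|$, the Picard map is therefore a contraction. With $m=|f-f'|$, induction shows that the difference of the iterates for $f$ and $f'$ has norm at most $2$. Thus $N(Y^f-Y^{f'})\le2$, and one more use of \eqref{BDG} and \eqref{kernel} gives \eqref{diff}.
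\end{proof}

Integrating \eqref{diff} against $e^{-|x|}\dd x$ gives the Feller property on $E$. We also fix $\tau_0\in(0,1/2]$ so small that, for $\tau\le\tau_0$,
\begin{equation}\label{short}
\P\Big[\big|Y^f(\tau,x)-Y^{f'}(\tau,x)-P_\tau(f-f')(x)\big|>\tfrac12P_\tau|f-f'|(x)\Big]\le\tfrac18.
\end{equation}
We will use three further consequences of the lemma.

\emph{Restarting.} By the stochastic Fubini theorem,
\begin{equation}\label{fubini}
P_\tau Y(t,\cdot)(x)=P_{t+\tau}f(x)+\int_0^t\int g(t+\tau-s,x-y)\si(Y(s,y))\,\Lambda(\dd s,\dd y),
\end{equation}
and this equals $\E[Y(t+\tau,x)\mid\F_t]$. By uniqueness, $Y(t+\cdot,\cdot)$ is the solution started from $Y(t,\cdot)$. So \eqref{diff} and \eqref{short} can be applied conditionally on $\F_t$.

\emph{Comparison.} Under Assumption~\ref{B}, bounded initial conditions $f\ge f'\ge0$ give $Y^f\ge Y^{f'}$ \cite[Theorem~3.3]{CK19}. Truncation and \eqref{diff} extend this to $f,f'\in E$.

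\emph{Adding an atom.} For $\zeta=(s,y,z)$, let $Y^{+\zeta}$ be $Y$ evaluated at $\mu+\delta_\zeta$. For $\nu$-almost every $\zeta$, it solves \eqref{mild} with the additional term $\si(Y(s,y))z\,g(\cdot-s,\cdot-y)$. Indeed, the Picard iterates satisfy the corresponding recursion, and the contraction \eqref{contract} lets us pass to the limit. So $Y^{+\zeta}$ agrees with $Y$ up to time $s$, and is restarted there from $Y(s,x)\dd x+\si(Y(s,y))z\,\delta_y$.

For $\rho>0$, let $R_\rho(\zeta)=(s+\rho/2,s+\rho]\times B(y,\sqrt\rho)$. Its volume is $c\rho^{1+d/2}$.

\begin{lemma}[An atom creates a peak]\label{peak}
There is $c_0>0$ with the following property. Let $\rho\le\tau_0$ and $m=\si(Y(s,y))z\ne0$. Given $\F_s$, with probability at least $1/2$, the inequality $(Y^{+\zeta}-Y)/m\ge c_0\rho^{-d/2}$ holds on at least three quarters of $R_\rho(\zeta)$.
\end{lemma}

\begin{proof}
On $R_\rho(\zeta)$ we have $g(\cdot-s,\cdot-y)\ge2c_0\rho^{-d/2}$ for a suitable $c_0$. By \eqref{short}, the inequality fails at each point with conditional probability at most $1/8$. Apply Markov's inequality to the volume of the set where it fails.
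\end{proof}

We fix $z_0>0$ such that $Z_0=\{|z|\ge z_0\}$ has $\la(Z_0)>0$, and record two elementary facts.
\begin{enumerate}
\item[(F1)] If $\pi$ is a finite measure with total mass $|\pi|$ and $\P[E_a]\ge c$ for all $a$, then $\int\one_{E_a}\pi(\dd a)\ge c|\pi|/2$ with probability at least $c/2$.
\item[(F2)] Let $Q$ be a space--time set of volume at most $1$, and call some atoms in $Q\times Z_0$ \emph{good}, by a rule that may depend on $\mu$. By Mecke's formula \cite[Theorem~4.1]{LP}, the expected number of good atoms is
\[
I=\int_{Q\times Z_0}\P[\zeta\text{ is good for }\mu+\delta_\zeta]\,\nu(\dd\zeta).
\]
Their number is at most a Poisson variable of mean $\la(Z_0)$. By the Cauchy--Schwarz inequality, a good atom exists with probability at least $cI^2$.
\end{enumerate}

\subsection{Proofs for Section~\ref{sec2}}

\begin{proof}[\textbf{Proof of Proposition~\ref{young}}]
Let $\phi(u)=u^2\wedge|u|$ and $J=\int H\,\dd(\mu-\nu)$. Split $H$ according to whether $|H|\le r$. Estimate the first part in $L^2$ and the second in $L^1$. This gives
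\begin{equation}\label{split}
\P[|J|>r]\le4\,\E\int\phi(H/r)\,\dd\nu,
\end{equation}
and, taking $r=1$,
\begin{equation}\label{splitL1}
\E|J|\le\Big(\E\int\phi(H)\,\dd\nu\Big)^{1/2}+2\,\E\int\phi(H)\,\dd\nu.
\end{equation}
For $d\ge3$ we have $1<\al<2$, so \eqref{level} implies
\begin{equation}\label{phig}
\int_0^\infty\!\!\int\phi(a\,g(t,x))\,\dd x\,\dd t=c_d|a|^\al\int_0^\infty\phi'(u)u^{-\al}\,\dd u=C|a|^\al.
\end{equation}
Take $H=g(t-s,x-y)\Phi(s,y)z$ in \eqref{split}. As $\phi$ is increasing on $[0,\infty)$, we may replace $\Phi(s,y)$ by $\xi$ on the right-hand side. Then \eqref{phig} gives the claim.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{upper}}]
Let $\xi$ satisfy $\P[\xi>r]=r^{-\al}$ for $r\ge1$, and let $K\ge2K_0\vee1$. Then \eqref{tailbound} says that $K\xi$ dominates $|Y(t,x)|$. This is true for the first Picard iterate $P_tf$. Suppose that it is true for $Y_n$. Then $\si^*(K\xi)$ dominates $|\si(Y_n)|$, and
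\[
\E[\si^*(K\xi)^\al]=\al K^\al I(K),\qquad I(K)=\int_K^\infty\frac{\si^*(u)^\al}{u^{1+\al}}\,\dd u.
\]
For $r\ge K$, Proposition~\ref{young} gives
\[
\P[|Y_{n+1}(t,x)|>r]\le\P\big[|(g\circledast\si(Y_n))(t,x)|>r/2\big]\le C\,m_\la(\al)I(K)\,(K/r)^\al.
\]
By \eqref{S}, we can choose $K$ with $Cm_\la(\al)I(K)\le1$. Then all iterates satisfy \eqref{tailbound}, and so does their limit.

For the integrand $H$ in \eqref{fubini},
\[
\E\int\phi(H)\,\dd\nu\le\int_\tau^\infty\!\!\int\!\!\int\E\big[\phi\big(g(s,y)\si^*(K\xi)z\big)\big]\,\la(\dd z)\,\dd y\,\dd s.
\]
By \eqref{phig}, this is the tail of a convergent integral. So \eqref{smooth} follows from \eqref{splitL1}.
\end{proof}

\subsection{Proofs for Section~\ref{sec3}}

\begin{proof}[\textbf{Proof of Proposition~\ref{key}}]
Let $K_1=\sup_t\E|Y(t,0)|$, and fix $t$ and $\eps$. No constant below depends on $t$.

\emph{Step 1: a tight random variable.} By \eqref{fubini}, $M_s=P_{t-s}Y(s,\cdot)(0)$ is a martingale on $[0,t]$ with terminal value $Y(t,0)$. At an atom $(s,y,z)$ it jumps by $g(t-s,y)\si(Y(s,y))z$. The compensator of $\sum_s((\Delta M_s)^2\wedge1)$ has terminal value
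\[
A=\int_0^t\!\!\int\!\!\int\big(g(t-s,y)^2\si(Y(s,y))^2z^2\wedge1\big)\,\dd\nu.
\]
Burkholder's weak-type inequality \cite{Burk} states that $\P[[M]_t>R]\le3R^{-1/2}\E|M_t|$. Stopping the sum when it first exceeds $R$, we obtain
\begin{equation}\label{Atight}
\P[A>R^2]\le(R+1)R^{-2}+3K_1R^{-1/2}.
\end{equation}

\emph{Step 2: reduction to unit cubes.} For integers $3\le j\le t$ and $i\in\mathbb Z^d$ with $|i|\le\sqrt j$, let
\[
Q=(t-j,t-j+1]\times(i+[0,1)^d),\qquad Q^*=(t-j,t-j+2]\times(i+[-1,2)^d).
\]
On $Q^*$ we have $g(t-s,y)\ge cj^{-d/2}$, and the sets $Q^*$ have bounded overlap. Hence
\[
A\ge c\sum_Qa_Q,\qquad a_Q=\int_{Q^*\times\R}\big(j^{-d}\si(Y(s,y))^2z^2\wedge1\big)\,\dd\nu.
\]
We will find numbers $v_j$, depending only on $d,\la,\si$, with $\sum_jj^{d/2}v_j=\infty$ and
\begin{equation}\label{cube}
\P[a_Q\ge c_\eps v_j]\ge c_\eps\qquad\text{whenever }j\ge j_\eps\text{ and }n_\eps(t-j)\ge\eps.
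\end{equation}
This suffices. Indeed, by \eqref{Atight} there is $R$, independent of $t$, with $\P[A>R]\le c_\eps/2$. Then
\[
R\ge\E[A;A\le R]\ge c\,c_\eps^2\sum_{j_\eps\le j\le t}j^{d/2}v_j\one_{\{n_\eps(t-j)\ge\eps\}},
\]
and we take $w_j=j^{d/2}v_j$.

\emph{Step 3: the case $d\le2$ or $m_\la(\al)=\infty$.} Let $v_j=\int(j^{-d}z^2\wedge1)\,\la(\dd z)$. If $n_\eps(t-j)\ge\eps$, the set $\{|\si(Y)|>\eps\}\cap Q$ has expected volume at least $\eps$, by homogeneity. So its volume is at least $\eps/2$ with probability at least $\eps/2$, which gives \eqref{cube}. If $d\le2$, the series diverges because $v_j\ge cj^{-d}$. If $m_\la(\al)=\infty$, this is due to the large jumps, since $m_\la(p)<\infty$. The series then diverges because $v_j\ge\la(|z|\ge j^{d/2})$ and
\begin{equation}\label{sumj}
\sum_{1\le j\le a^{2/d}}j^{d/2}\ge c\,a^\al\qquad\text{for }a\ge1.
\end{equation}

\emph{Step 4: the integral in \eqref{S} diverges.} Then $\si^*$ is unbounded. Let
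\[
u_j=\inf\{u\ge1:\si^*(u)\ge j^{d/2}\},\qquad v_j=u_j^{-\al}.
\]
By Fubini's theorem and \eqref{sumj},
\[
\sum_jj^{d/2}v_j=\al\int_1^\infty u^{-1-\al}\sum_{1\le j\le\si^*(u)^{2/d}}j^{d/2}\,\dd u=\infty.
\]
Define $\rho$ by $c_0\eps z_0\rho^{-d/2}=2u_j$. For large $j$ we have $\rho\le\tau_0$. For $\zeta\in Q\times Z_0$, the set $R_\rho(\zeta)$ then lies in $Q^*$ and has volume $c_\eps'v_j$.

Call an atom $\zeta=(s,y,z)$ good if the solution has modulus at least $u_j$ on at least half of $R_\rho(\zeta)$. By Assumption~\ref{A}, $|\si(Y)|\ge cj^{d/2}$ at these points. So a single good atom implies $a_Q\ge c_\eps v_j$.

By Lemma~\ref{peak}, with probability at least $\frac12\P[|\si(Y(s,y))|>\eps]$, we have $|Y^{+\zeta}-Y|\ge2u_j$ on three quarters of $R_\rho(\zeta)$. By Markov's inequality, $|Y|\le u_j$ on three quarters of $R_\rho(\zeta)$, except with probability $4K_1/u_j$. If both events occur, $\zeta$ is good for $\mu+\delta_\zeta$. So the integral in (F2) is at least $\la(Z_0)(\eps/2-4K_1/u_j)$. Since $u_j\to\infty$, this proves \eqref{cube}.
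\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Theorem~\ref{upper} shows that (1) implies (2), and (2) implies (3) because $\al>1$.

Next assume (1). Then $\|\si(Y^\theta(t,x))\|_p$ is bounded, so \eqref{BDG} and \eqref{fubini} give
\[
\big\|Y^\theta(t,x)-P_\eta Y^\theta(t-\eta,\cdot)(x)\big\|_p\le C\eta^{\chi/p}\qquad(\eta\le1\le t).
\]
The operator $P_\eta$ maps bounded subsets of $L^1(e^{-|x|/2}\dd x)$ to relatively compact subsets of $E$. So the fields $P_\eta Y^\theta(t-\eta,\cdot)$, $t\ge1$, are tight in $E$ for each $\eta$, and hence so are the fields $Y^\theta(t,\cdot)$. By the Krylov--Bogoliubov argument, any limit point of the time averages of their laws is invariant. It is homogeneous, and has mean $\theta$ by (2). It is nontrivial because $\si(\theta)\ne0$. This proves (4).

Now suppose that \eqref{S} fails, and let $Y$ be a homogeneous solution that is bounded in $L^1$. Proposition~\ref{key} shows that $\liminf_{s\to\infty}n_\eps(s)\le\eps$ for every $\eps$. So $\si(Y(s_n,0))\to0$ in probability along some sequence $s_n\to\infty$. By Assumption~\ref{A}, $\si$ has a zero $u_0$ and $Y(s_n,0)\to u_0$ in probability. If $Y=Y^\theta$ were uniformly integrable, this would give $\theta=u_0$, which is excluded. If $Y$ is started from an invariant measure, that measure must be the point mass at $u_0$. So (3) and (4) both fail.
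\end{proof}

The next lemma says that the $L^1$ distance of two solutions decreases as long as they are not locally ordered.

\begin{lemma}\label{couple}
Let Assumption~\ref{B} hold. Let $U,V$ be solutions driven by the same noise, jointly homogeneous with it and with finite means. Put $\delta(t)=\E|U(t,0)-V(t,0)|$ and
\[
o_\tau(t)=\E\big[P_\tau(U-V)^+(t,\cdot)(0)\wedge P_\tau(U-V)^-(t,\cdot)(0)\big].
\]
Then $\delta$ is nonincreasing, and $o_{\tau_0}(t)\le4(\delta(t)-\delta(t+\tau_0))$.
\end{lemma}

\begin{proof}
Let $\overline U$ and $\underline U$ be the solutions started at time $t$ from $U\vee V$ and $U\wedge V$. By comparison, at all later times,
\[
|U-V|\le\overline U-\underline U-(\overline U-U)\wedge(\overline U-V),
\]
and $\overline U-U$ and $\overline U-V$ are nonnegative. Means are conserved, so $\E[\overline U-\underline U]=\delta(t)$. This proves the monotonicity. At time $t$, the differences $\overline U-U$ and $\overline U-V$ equal $(U-V)^-$ and $(U-V)^+$. By \eqref{short}, with conditional probability at least $3/4$, both differences at $(t+\tau_0,0)$ are at least half of their conditional means. Taking expectations gives the inequality.
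\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{complete}}]
By comparison, it suffices to treat $Y=Y^\theta$ with $\theta>0$. Suppose that $\E[Y(t_n,0)\wedge1]\ge b>0$ along a sequence $t_n\to\infty$.

For $j\ge1$, the field $Y^{\theta,j}(t_n,\cdot)$ has the law of $Y(t_n-j,\cdot)$. View these fields as random measures with the vague topology. They have intensity $\theta$, so along a subsequence they converge jointly in law to random measures $(\gamma_j)_{j\ge1}$. The limits are jointly homogeneous, with intensity at most $\theta$. We establish three properties.

\emph{(i) $\E[P_j\gamma_j(0)\wedge1]\ge b$ for all $j$.} By \eqref{fubini} and Jensen's inequality, $\E[P_jY(t_n-j,\cdot)(0)\wedge1]\ge b$. This passes to the limit, because the bound on the intensity controls the contribution from outside a large ball.

\emph{(ii) For all $i,j$, almost surely $\gamma_i\le\gamma_j$ or $\gamma_j\le\gamma_i$.} Apply Lemma~\ref{couple} to $U=Y^{\theta,i}$ and $V=Y^{\theta,j}$. Since $\delta$ converges, $o_{\tau_0}(t_n)\to0$. So on each fixed ball, the smaller of the integrals of $(U-V)^+$ and $(U-V)^-$ at time $t_n$ tends to zero in $L^1$. Let $\psi,\psi'\ge0$ be continuous with compact support. It follows that, almost surely, $\int\psi\,\dd(\gamma_i-\gamma_j)$ and $\int\psi'\,\dd(\gamma_j-\gamma_i)$ are not both positive. Taking $\psi,\psi'$ from a countable dense family gives (ii).

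\emph{(iii) There are indices $j_k$ with $\gamma_{j_k}\to0$ vaguely in probability.} Let $B$ be the open unit ball and let $\eta>0$. Suppose that $\P[\gamma_j(B)>\eta]>\eta$. Then the same inequality holds for $\int_BY(t_n-j,x)\,\dd x$ when $n$ is large. By \eqref{short} with $f'=0$,
\[
\P[Y(t_n-j+r,0)\ge c\eta]\ge\eta/2\qquad\text{for }r\in[\tau_0/2,\tau_0].
\]
Hence $n_\eps(t_n-j)\ge\eps$ for some $\eps>0$ that depends only on $\eta$. By Proposition~\ref{key}, the sum of $w_j$ over all such $j$ is finite. Since $\sum_jw_j=\infty$, some $j$ has $\P[\gamma_j(B)>\eta]\le\eta$. Letting $\eta\to0$ and using homogeneity gives (iii).

Now fix $i$ and let $j=j_k$ with $k\to\infty$. By (ii) and (iii), the event $\{\gamma_i\neq0\}\setminus\{\gamma_j\le\gamma_i\}$ has probability tending to zero. The event $\{\gamma_j\le\gamma_i\}$ is translation invariant, so
\[
\E[P_j\gamma_j(0);\gamma_j\le\gamma_i]=|B|^{-1}\E[\gamma_j(B);\gamma_j\le\gamma_i]\to0
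\]
by dominated convergence. Thus $P_{j_k}\gamma_{j_k}(0)\to0$ in probability on $\{\gamma_i\ne0\}$ for each $i$, and hence on the union of these events. Outside the union it equals zero. This contradicts (i).

The remaining statements follow because $Y^\theta(t,0)\to0$ in probability while its mean stays equal to $\theta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{finite}}]
By \eqref{diff} with $f'=0$, the integral of $\E[\si(Y)^p]$ over $[0,t]\times\R^d$ is finite. The stochastic Fubini theorem gives
\[
W_t=W_0+\int_0^t\!\!\int\!\!\int\si(Y(s,y))z\,\dd(\mu-\nu).
\]
Write $I_0$ for the integral in the theorem, and $h(u)=\si(u)/u$.

\emph{Extinction when $I_0=\infty$.} Since $W$ converges, it has finitely many jumps of size at least $\si(1)z_0$. The compensator of their number is then finite too. So the space--time set $\{Y\ge1\}$ has finite volume almost surely.

For $k\in\mathbb N$ and a unit lattice cube $D\subset\R^d$, let $y_{k,D}=\int_DY(k,x)\,\dd x$. We condition on $\F_k$. At each point of $Q=(k+\tau_0/2,k+\tau_0]\times D$, \eqref{short} shows that $Y\ge c_1y_{k,D}$ with probability at least $7/8$. Put
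\[
m_{k,D}=\si(c_1y_{k,D}\wedge1),\qquad\rho=c_2m_{k,D}^{2/d},
\]
with $c_2$ so small that $\rho\le\tau_0$ and $c_0z_0c_2^{-d/2}\ge1$. Call an atom $\zeta\in Q\times Z_0$ good if the solution is at least $1$ on half of $R_\rho(\zeta)$. By Lemma~\ref{peak} and (F2), a good atom exists with conditional probability at least $c$. It contributes a volume of at least $c\,m_{k,D}^\al$ to $\{Y\ge1\}$, within distance one of $D$.

Let $V_k$ be the volume of $\{Y\ge1\}\cap((k,k+1]\times\R^d)$, and let $b_k=\sum_Dm_{k,D}^\al$. By (F1), $\P[V_k\ge cb_k\mid\F_k]\ge c$. Since $\sum_kV_k<\infty$, the conditional Borel--Cantelli lemma gives
\begin{equation}\label{bk}
\sum_kb_k<\infty\qquad\text{almost surely}.
\end{equation}

Suppose that $\P[W_\infty>0]>0$. Then $G=\{2a\le W_t\le K\text{ for all }t\}$ has positive probability for some $a,K>0$. The mass in the cubes with $y_{k,D}\le\eta k^{-d/2}$ has expectation at most
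\[
\sum_D\Big(\eta k^{-d/2}\wedge\int_DP_kf\Big),
\]
which tends to zero with $\eta$, uniformly in $k$. So we can fix $\eta$ such that, for every $k$, with probability at least $\P[G]/2$, the cubes with $\eta k^{-d/2}<y_{k,D}\le K$ carry a mass of at least $a$. Let $r_k=c_1\eta k^{-d/2}$. For these cubes and large $k$, the hypothesis on $h$ gives
\[
m_{k,D}^\al\ge c\,h(r_k)^\al r_k^{\al-1}y_{k,D}=c\,k^{-1}h(r_k)^\al y_{k,D}.
\]
Thus $\P[b_k\ge ck^{-1}h(r_k)^\al]\ge\P[G]/2$ for large $k$. The hypothesis on $h$ and $I_0=\infty$ imply $\sum_kk^{-1}h(r_k)^\al=\infty$. Applying (F1) to the partial sums, we find that $\sum_kb_k=\infty$ with positive probability. This contradicts \eqref{bk}.

\emph{Survival when $I_0<\infty$.} By comparison, we may replace $f$ by a small multiple of $f$. Fix $\eta\in(0,1]$, and let $T$ be the first time at which $W$ has a jump larger than $\eta$. Put $H(s,y,z)=\si(Y(s,y))z\one_{\{s\le T\}}$. For a finite horizon $t_1$, let
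\[
S=\E\int_{\{s\le t_1\}}(H\wedge\eta)^\al\,\dd\nu,
\]
which is finite because $p<\al$. Before time $T$, the part of the noise with $H>\eta$ contributes only its negative compensator. So $Y(t,x)\le P_tf(x)+J(t,x)$ for $t<T$, where
\[
J(t,x)=\int_0^t\!\!\int\!\!\int g(t-s,x-y)H\one_{\{H\le\eta\}}\,\dd(\mu-\nu).
\]
Integrating \eqref{split} over $(t,x)$ and using \eqref{phig} gives $\int_0^{t_1}\!\int\P[|J|>r]\le CSr^{-\al}$. The function $\phi$ is comparable to a convex function. So Jensen's inequality and \eqref{phig} give $|\{(t,x):P_tf(x)>r\}|\le CW_0^\al r^{-\al}$. Hence
\[
\E\big|\{(t,x):t<T\wedge t_1,\ Y(t,x)>r\}\big|\le C(W_0^\al+S)r^{-\al}.
\]
For every nondecreasing left-continuous $\psi$ with $\psi(0)=0$, it follows that
\begin{equation}\label{psi}
\E\int_0^{T\wedge t_1}\!\!\int\psi(Y(t,x))\,\dd x\,\dd t\le C(W_0^\al+S)\int_0^\infty\frac{\psi(u)}{u^{1+\al}}\,\dd u.
\end{equation}

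Take first $\psi(u)=\int(\si(u)z\wedge\eta)^\al\,\la(\dd z)$. The left-hand side of \eqref{psi} is then $S$. For $\eta=1$, the last integral is at most
\[
C\int z^\al\big(I_0+1+\log^+(1/z)\big)\,\la(\dd z)<\infty.
\]
By dominated convergence, it tends to zero with $\eta$. So for any $\eps\in(0,1)$ we can choose $\eta$, independently of $f$ and $t_1$, such that $S\le\eps W_0^\al$. Next take $\psi(u)=\int Luz\one_{\{Luz>\eta\}}\,\la(\dd z)$ and let $t_1\to\infty$. This gives
\[
\E\int H\one_{\{H>\eta\}}\,\dd\nu\le C\,m_\la(\al)\,\eta^{1-\al}W_0^\al.
\]
For small $W_0$, therefore, with probability at least $3/4$ we have both $T=\infty$ and $\int H\one_{\{H>\eta\}}\,\dd\nu\le W_0/4$. By \eqref{BDG}, the integral $\int H\one_{\{H\le\eta\}}\,\dd(\mu-\nu)$ exceeds $W_0/4$ in modulus with probability at most $C\eps$. Choosing first $\eps$ and then $W_0$ small, we get $\P[W_\infty\ge W_0/2]\ge1/2$.
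\end{proof}

\subsection{Proofs for Section~\ref{sec4}}

\begin{proof}[\textbf{Proof of Theorem~\ref{ergodic}}]
Let $U,V$ be as in Lemma~\ref{couple}, defined from time $0$ on. By homogeneity,
\[
\delta(t)=\E\big|P_\tau(U-V)(t,\cdot)(0)\big|+2o_\tau(t).
\]
Since $g(\tau,\cdot)\le C_{\tau,R}\,g(\tau_0,\cdot)$ on $B(0,R)$,
\[
o_\tau(t)\le C_{\tau,R}\,o_{\tau_0}(t)+\delta(0)\int_{|y|>R}g(\tau,y)\,\dd y.
\]
For $T\ge1$, Lemma~\ref{couple} provides a time $t\le T$ with $o_{\tau_0}(t)\le C\delta(0)/T$. As $\delta(T)\le\delta(t)$, we obtain
\begin{equation}\label{merge}
\delta(T)\le\sup_t\E\big|P_\tau(U-V)(t,\cdot)(0)\big|+\delta(0)\Big(\frac{C_{\tau,R}}T+2\int_{|y|>R}g(\tau,y)\,\dd y\Big).
\end{equation}

(1) For $s'<s$, apply \eqref{merge} to $U=Y^{\theta,s'}$ and $V=Y^{\theta,s}$, from time $s$ on. The initial distance is at most $2\theta$. By \eqref{smooth}, the first term tends to zero as $\tau\to\infty$, uniformly in $s$ and $s'$. Choosing $\tau$, then $R$, then $-s$ large shows that $Y^{\theta,s}(t,x)$ is Cauchy in $L^1$. By \eqref{tailbound}, it converges in $L^q$ for $q<\al$, and the limit satisfies \eqref{tailbound}. Stationarity and the value of the mean follow at once.

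To obtain \eqref{eternal}, apply \eqref{splitL1} to the difference of the two stochastic integrals. For its integrand $H$, the function $\E[\phi(H)]$ tends to zero pointwise. It is bounded by $C\,\E[\phi(g\,\si^*(K\xi)z)]$, which is integrable by \eqref{phig}.

(2) Let $f$ be bounded. The mean ergodic theorem gives $P_sf(0)\to\theta$ in $L^1$ as $s\to\infty$. Together with \eqref{smooth} and \eqref{merge}, this shows that $\E|Y^f(t,0)-Y^\theta(t,0)|\to0$. By (1) and time stationarity, $\E|Y^\theta(t,0)-\bar Y^\theta(t,0)|\to0$ as well. For general $f$, let $\theta_n$ be the mean of $f\wedge n$. By comparison, $Y^f-Y^{f\wedge n}$ and $\bar Y^\theta-\bar Y^{\theta_n}$ are nonnegative with mean $\theta-\theta_n$. Now let $n\to\infty$.

(3) The law of $\bar Y^\theta(0,\cdot)$ is invariant by (1) and the Feller property. Conversely, decompose a homogeneous invariant measure with finite mean into its spatially ergodic components. By (2), the solution started from a component with mean $\theta$ converges in law in $E$ to $\bar Y^\theta(0,\cdot)$. By invariance, the measure equals the corresponding mixture.
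\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{tails}}]
We first show that, for $Y=Y^\theta$ and for $Y=\bar Y^\theta$,
\begin{equation}\label{lowtail}
\liminf_{r\to\infty}r^\al\,\P[|Y(t,0)|>r]\ge c_d\,m_\la(\al)\,\E[|\si(Y(t,0))|^\al].
\end{equation}
Fix $K>1$ and $\eta>0$. Let $N$ count the atoms $(s,y,z)$ with $s<t$ and
\[
1/K\le|z|\le K,\qquad|\si(Y(s,y))|<K,\qquad g(t-s,y)\,|\si(Y(s,y))z|>(1+\eta)r.
\]
By \eqref{level}, they lie in a deterministic set of $\nu$-measure $O(r^{-\al})$, on which $t-s\to0$ uniformly as $r\to\infty$. So $\E[N;N\ge2]=O(r^{-2\al})$, and
\[
\P[|Y(t,0)|>r]\ge\E[N;|Y(t,0)|>r]-O(r^{-2\al}).
\]
For $\zeta$ in this set, consider the event that $\zeta$ is counted while $|Y^{+\zeta}(t,0)|\le r$. Its probability tends to zero uniformly, by \eqref{diff} and because $Y(t,0)/r\to0$. Mecke's formula gives $\E[N;|Y(t,0)|>r]=\E[N]-o(r^{-\al})$.

The law of $Y(s,y)$ does not depend on $y$, and it is continuous in $s$. For $Y^\theta$ this follows from \eqref{BDG} and the continuity of translations in $L^p$. Substitute $(t-s,y)=(r^{-2/d}s',r^{-1/d}y')$ in the compensation formula for $\E[N]$. Fatou's lemma and \eqref{level} give
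\[
\liminf_{r\to\infty}r^\al\E[N]\ge\frac{c_d}{(1+\eta)^\al}\,\E\big[|\si(Y(t,0))|^\al;|\si(Y(t,0))|<K\big]\int_{1/K\le|z|\le K}|z|^\al\,\la(\dd z).
\]
Letting $K\to\infty$ and $\eta\to0$ proves \eqref{lowtail}.

(1) If $Y^\theta$ is not intermittent, apply Theorems~\ref{main} and~\ref{upper}. Otherwise \eqref{S} fails. The right-hand side of \eqref{lowtail} is positive, because $Y^\theta(t,0)$ has mean $\theta$ and $\si$ has at most one zero, which is not $\theta$. It is infinite if $m_\la(\al)=\infty$. In the remaining case, the integral in \eqref{S} diverges. Since \eqref{lowtail} gives $\P[|Y^\theta(t,0)|>r]\ge cr^{-\al}$ for large $r$, Assumption~\ref{A} implies $\E[|\si(Y^\theta(t,0))|^\al]=\infty$. So the right-hand side of \eqref{lowtail} is again infinite.

(2) The constant is positive because $\theta>0$, and finite by \eqref{tailbound} and \eqref{S}. In view of \eqref{lowtail}, only the upper bound remains. Fix $K>1$, and split the integral in \eqref{eternal} at $(t,x)=(0,0)$ as $J_1+J_2+J_3$. Here $J_3$ is the part where $\si(\bar Y^\theta)>K$ or $z\notin[1/K,K]$. Of the rest, $J_1$ is the part over $Q=(-1,0)\times B(0,1)$ and $J_2$ is the part outside $Q$.

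By stationarity, \eqref{split} and \eqref{phig}, we have $\P[|J_3|>r]\le\eps_Kr^{-\al}$, where $\eps_K\to0$ as $K\to\infty$. Since $d\ge3$, the function $g(-s,y)^2$ is integrable outside $Q$. So $J_2$ has finite variance, and its tail is $o(r^{-\al})$.

The compensator in $J_1$ is nonnegative. So $J_1$ is at most a sum of terms $g(-s,y)m$ with $0\le m\le K^2$, one for each of the $N'$ atoms in $Q\times[1/K,K]$. If this sum exceeds $r$, then either one term exceeds $(1-\eta)r$, or two atoms have $K^2g(-s,y)>\eta r/N'$. Given $N'$, the atoms are independent and uniform in $Q$, so the second event has probability $O(r^{-2\al})$ by \eqref{level}. By the compensation formula, the first has probability at most
\[
c_d\,m_\la(\al)\,\E[\si(\bar Y^\theta(0,0))^\al]\,((1-\eta)r)^{-\al}.
\]
Finally,
\[
\P[\bar Y^\theta(0,0)>r]\le\P[J_1>(1-2\eta)r-\theta]+\P[|J_2|>\eta r]+\P[|J_3|>\eta r].
\]
Multiply by $r^\al$, and let $r\to\infty$, $K\to\infty$ and $\eta\to0$ in this order.
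\end{proof}

\begin{thebibliography}{99}

\bibitem{BCL} Q.~Berger, C.~Chong, and H.~Lacoin. The stochastic heat equation with multiplicative L\'evy noise: existence, moments, and intermittency. \emph{Comm. Math. Phys.}, 402:2215--2299, 2023.

\bibitem{Burk} D.L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.}, 1:19--42, 1973.

\bibitem{HChen} H.~Chen. Martin boundary and invariant fields of multiplicative SHE. arXiv:2602.16126, 2026.

\bibitem{CCKK} L.~Chen, M.~Cranston, D.~Khoshnevisan, and K.~Kim. Dissipation and high disorder. \emph{Ann. Probab.}, 45:82--99, 2017.

\bibitem{CD} L.~Chen and R.C. Dalang. Moments and growth indices for the nonlinear stochastic heat equation with rough initial conditions. \emph{Ann. Probab.}, 43:3006--3051, 2015.

\bibitem{CE} L.~Chen and N.~Eisenberg. Invariant measures for the nonlinear stochastic heat equation with no drift term. \emph{J. Theor. Probab.}, 37:1357--1396, 2024.

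\bibitem{CX} L.~Chen and P.~Xia. Asymptotic properties of stochastic partial differential equations in the sublinear regime. arXiv:2306.06761, 2023.

\bibitem{Chong} C.~Chong. L\'evy-driven Volterra equations in space and time. \emph{J. Theor. Probab.}, 30:1014--1058, 2017.

\bibitem{CK19} C.~Chong and P.~Kevei. Intermittency for the stochastic heat equation with L\'evy noise. \emph{Ann. Probab.}, 47:1911--1948, 2019. arXiv:1707.04895.

\bibitem{CK22} C.~Chong and P.~Kevei. Extremes of the stochastic heat equation with additive L\'evy noise. \emph{Electron. J. Probab.}, 27, 2022.

\bibitem{CK23} C.~Chong and P.~Kevei. A landscape of peaks: the intermittency islands of the stochastic heat equation with L\'evy noise. \emph{Ann. Probab.}, 51:1449--1501, 2023.

\bibitem{CG} J.T. Cox and A.~Greven. Ergodic theorems for infinite systems of locally interacting diffusions. \emph{Ann. Probab.}, 22:833--853, 1994.

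\bibitem{GdH} A.~Greven and F.~den Hollander. Phase transitions for the long-time behavior of interacting diffusions. \emph{Ann. Probab.}, 35:1250--1306, 2007.

\bibitem{GL} Y.~Gu and J.~Li. Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher. \emph{SIAM J. Math. Anal.}, 52:5422--5440, 2020.

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, Cambridge, 2018.

\bibitem{LS} T.M. Liggett and F.~Spitzer. Ergodic theorems for coupled random walks and other systems with locally interacting components. \emph{Z. Wahrsch. Verw. Gebiete}, 56:443--468, 1981.

\bibitem{RR} B.S. Rajput and J.~Rosi\'nski. Spectral representations of infinitely divisible processes. \emph{Probab. Theory Relat. Fields}, 82:451--487, 1989.

\bibitem{SLB} E.~Saint Loubert Bi\'e. \'Etude d'une EDPS conduite par un bruit poissonnien. \emph{Probab. Theory Relat. Fields}, 111:287--321, 1998.

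\bibitem{Shiga} T.~Shiga. Ergodic theorems and exponential decay of sample paths for certain interacting diffusion systems. \emph{Osaka J. Math.}, 29:789--807, 1992.

\bibitem{SW} Y.~Shiozawa and J.~Wang. Lyapunov exponents and growth indices for fractional stochastic heat equations with space-time L\'evy white noise. arXiv:2509.23534, 2025.

\end{thebibliography}

\end{document}
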